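\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\N{\mathcal{N}}
\def\Om{\mathcal{O}}
\def\X{\mathcal{X}}
\def\Xd{\dot{\mathcal{X}}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\let\eps=\varepsilon
\let\pa=\partial

\begin{document}

\title[Summing the long-time asymptotics of nonlinear diffusion]
{Exact summation and convergence of the long-time asymptotics of
nonlinear diffusion in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long-time expansions of nonlinear diffusion about the Barenblatt solution
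involve a fixed number of terms and a limit in time. We show that for the
porous medium equation the expansion represents the solution exactly. In
every dimension and for every exponent $m>1$, the pressure of a compactly
supported solution eventually continues analytically across its free
boundary, and at each fixed large time it equals the Abel sum of its
asymptotic series. In one dimension, and for radial solutions in all
dimensions, the series converges for almost every $m$: the rescaled pressure
is given by a holomorphic function of the similarity variable and two powers
of time. In that setting the nonlinear flow is analytically conjugate to its
linearization, and the asymptotic coefficients put the solutions, viewed at
large times, in bijection with the sequences obeying an explicit growth
bound.
\end{abstract}

\maketitle

\section{Introduction}

For $m>\frac{n-2}{n}$, nonnegative integrable solutions of
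\begin{equation}\label{pm}
\rho_\tau=\frac1m\Delta\rho^m ,\qquad \rho=\rho(\tau,y),\quad y\in\R^n ,
\end{equation}
approach the self-similar Barenblatt solution \cite{V}. Sharp rates go back
to Carrillo--Toscani \cite{CT}, Otto \cite{O} and del Pino--Dolbeault
\cite{DD}. The dynamical systems approach to finer asymptotics treats the
Barenblatt profile as a fixed point and reads the corrections off the
linearized flow. Denzler, Koch and McCann \cite{DKM} carried this out for
fast diffusion, $m<1$, where only finitely many eigenvalues precede a
continuous spectrum \cite{DM}. They contrast this with the porous medium
range $m>1$. There Angenent \cite{A1} had obtained a full expansion in one
dimension from the spectral calculation of Zel'dovich and Barenblatt
\cite{ZB}, and they point to Koch's thesis \cite{K} as a route to higher
dimensions. Seis took that route. He found the spectrum \cite{S1},
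constructed invariant manifolds, and computed the first three corrections
\cite{S2}. Kienzler, Koch and V\'azquez \cite{KKV} showed that every
compactly supported solution eventually becomes smooth up to its free
boundary. Related results for extinction on bounded domains are in
\cite{CMS,CS}.

These expansions all fix the number of terms and let $\tau\to\infty$. For the
heat equation much more is true. The Hermite series of a compactly supported
datum converges, its coefficients determine the solution, and in these
coefficients the flow is diagonal. The purpose of this paper is to prove
nonlinear versions of these three statements for $m>1$, the range in which
the spectrum is discrete.

Fix $m>1$ and set
\[
\nu=\frac1{m-1},\qquad \beta=\frac1{2+n(m-1)}=\frac{\nu}{2\nu+n}.
\]
A \emph{solution} will mean a nonnegative weak solution of \eqref{pm} whose
datum, at some initial time, is bounded, compactly supported and nonzero. By
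scaling we give it the mass of the Barenblatt solution with front
$|y|=\tau^\beta$. Two solutions are \emph{equivalent} if they coincide for
all large $\tau$. We rescale the pressure $P=\rho^{m-1}$ by
\begin{equation}\label{scale}
P(\tau,y)=\tfrac\beta\nu\,\tau^{2\beta-1}v(t,x),\qquad
x=\tau^{-\beta}y,\qquad t=\tfrac\beta\nu\log\tau .
\end{equation}
The Barenblatt pressure becomes the positive part of
$v_B=\frac12(1-|x|^2)$. On the set $\{v>0\}$, the difference $\phi=v-v_B$
solves
\begin{equation}\label{phi}
\phi_t=L\phi+\phi\Delta\phi+\nu|\nabla\phi|^2,\qquad
L=v_B\Delta-\nu x\cdot\nabla .
\end{equation}
The operator $-L$ has polynomial eigenfunctions of degree $\ell+2k$, with
eigenvalues
\begin{equation}\label{eig}
\lambda_{\ell k}=\nu(\ell+2k)+k(2k+2\ell+n-2),\qquad \ell,k\ge0,
\end{equation}
where $\ell\le1$ if $n=1$. Let $\Sigma$ be the additive semigroup generated
by the nonzero eigenvalues. Its elements have the form $a\nu+b$ with integers
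$a\ge1$, $b\ge0$. We write
\[
e^{\eps\pa_t^3}(t^ke^{-\mu t}):=(-\pa_\mu)^k e^{-\eps\mu^3-\mu t}.
\]
On a pure exponential this is multiplication by $e^{-\eps\mu^3}$.

\begin{theorem}[Exact summation of the long-time expansion]\label{t-sum}
Fix $m>1$ and $n\ge1$. For every solution there exist a time $t_1$ and a real
analytic function $\phi$ such that, for $t>t_1$, we have $v=(v_B+\phi)_+$ on
$|x|\le2$ and $v=0$ elsewhere. Moreover there are polynomials $p_\mu(t,x)$,
$\mu\in\Sigma$, for which the following hold uniformly on $|x|\le2$.

{\rm(a)} For all $R'<R$,
\begin{equation}\label{exp}
\phi(t,x)=\sum_{\mu<R}e^{-\mu t}p_\mu(t,x)+O(e^{-R't})
\qquad\text{as }t\to\infty .
\end{equation}
The degrees of $p_\mu$ in $t$ and in $x$ are at most $\mu/\nu$. If $m$ is
irrational, $p_\mu$ does not depend on $t$. The recursion \eqref{rec}
computes all $p_\mu$ from the \emph{asymptotic coefficients} $\psi_\mu$,
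defined as the components of $p_\mu(0,\cdot)$ in $\ker(L+\mu)$.

{\rm(b)} There are numbers $R_j\in[j,j+1]$, depending only on $m$ and $n$,
such that at every fixed time $t>t_1$
\begin{equation}\label{abel}
\phi(t,x)=\lim_{\eps\downarrow0}\ \lim_{j\to\infty}\ \sum_{\mu<R_j}
e^{\eps\pa_t^3}\big(e^{-\mu t}p_\mu(t,x)\big).
\end{equation}

{\rm(c)} Solutions with the same asymptotic coefficients are equivalent. So
are solutions whose rescaled pressures approach each other faster than every
exponential.
\end{theorem}

Part (a) extends Angenent's expansion to all dimensions. Its existence is
anticipated in \cite{S2}, where it is observed that every order is accessible
in principle. To our knowledge (b), (c) and the next two theorems are new
even for $n=1$.

Call a solution \emph{symmetric} if $n=1$, or if $n\ge2$ and it is radial.
No parity is assumed when $n=1$. The relevant eigenvalues are then simple:
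\[
\lambda_d=\nu d+\tfrac12d(d+n-2),\qquad d\in\D:=
\begin{cases}\{1,2,3,\dots\}&n=1,\\ \{2,4,6,\dots\}&n\ge2 .\end{cases}
\]
Let $c_d$ be the coefficient of $x^d$ (of $|x|^d$ if $n\ge2$) in
$\psi_{\lambda_d}$. Call $m$ \emph{Diophantine} if for some $c,\gamma>0$
\begin{equation}\label{dio}
|a\nu+b|\ge c|a|^{-\gamma}\qquad\text{for all integers }a\ne0\text{ and }b .
\end{equation}
This holds for almost every $m$, and for every irrational algebraic $m$.

\begin{theorem}[Convergence, and classification of solutions]\label{t-conv}
Let $m>1$ be Diophantine and $n\ge1$.

{\rm(a)} For every symmetric solution the series in \eqref{exp} converges
absolutely to $\phi$ at large times. More precisely,
\[
\phi=\Phi\big(\tau^{-\beta},\tau^{-(m-1)\beta},x\big)
\]
with $\Phi$ holomorphic near $\{(0,0)\}\times\{|x|\le2\}$.

{\rm(b)} The map $\rho\mapsto(c_d)_{d\in\D}$ is a bijection from the
equivalence classes of symmetric solutions onto the real sequences with
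\begin{equation}\label{growth}
\sup_d|c_d|^{1/d^2}<\infty .
\end{equation}
\end{theorem}

The implicit function theorem then gives the following.

\begin{cor}[Convergent series for the free boundary]
Under the same hypotheses, the free boundary of a symmetric solution lies at
distance $\tau^\beta\,\Gamma(\tau^{-\beta},\tau^{-(m-1)\beta})$ from the
origin for large $\tau$, where $\Gamma$ is a convergent power series with
$\Gamma(0,0)=1$. For $n=1$ there is one such series for each of the two
fronts.
\end{cor}

Theorem \ref{t-conv} rests on a theorem of Poincar\'e type. In Section
\ref{s-arc} we describe a symmetric solution, modulo translations and
scalings, by a curve $f(\sigma)$ in a Banach space $\Xd^3_2$ of analytic
functions. It solves the autonomous equation \eqref{feq}, and the Barenblatt
solution corresponds to $f=0$. Let $\A$ denote the linearization at $0$.

\begin{theorem}[Analytic conjugacy to the linearized flow]\label{t-lin}
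Let $m>1$ be Diophantine. There is a real analytic diffeomorphism
$\mathcal H$ between neighborhoods of $0$ in $\Xd^3_2$, with
$\mathcal H(0)=0$ and $D\mathcal H(0)=I$, such that
$f(\sigma)=\mathcal H(e^{\sigma\A}\tilde c)$ solves \eqref{feq} for every
small $\tilde c$. Every symmetric solution has this form from some time on.
\end{theorem}

\begin{remark}[Scope]
Without symmetry, or without \eqref{dio}, we prove summability but not
convergence. Rational exponents have resonances, such as
$\lambda_3+\lambda_5=\lambda_6$ for $m=2$, $n=1$. We make no claim about
$m<1$, nor about the solution at times before $t_1$.
\end{remark}

Expansions and normal forms for a dissipative equation were developed by
Foias and Saut \cite{FS} for the Navier--Stokes system. Linearization
theorems in infinite dimensions are due to Zehnder \cite{Z} and Nikolenko
\cite{N}. The problem here differs in being quasilinear and degenerate, with
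a free boundary.

\section{Obstructions, Strategy, and Notation}

The term with exponent $\mu$ is obtained from earlier terms by applying
$(L+\mu)^{-1}$ to an expression with two derivatives. These derivatives can
cost a factor $\mu$. The resolvent gains only the distance from $\mu$ to the
spectrum, which is at most of order $\sqrt\mu$ and can be very small. Direct
estimates of the recursion therefore suggest factorial growth.

For Theorem \ref{t-sum} we avoid estimating the recursion. The nonlinearity
decays exponentially, so the equation stays parabolic in complex time
directions that are exponentially close to the imaginary axis. We exploit
this with Angenent's parameter trick \cite{A2}. The resulting domain of
holomorphy is large enough for a Phragm\'en--Lindel\"of principle, as in
Ilyashenko's work on limit cycles \cite{I}. Applied to projections onto
polynomials of high degree, this principle continues the pressure across the
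free boundary. Applied to a differential operator which annihilates the first
terms of the series, it bounds the Laplace transform between its poles. The
summation factor in \eqref{abel} is of the kind used by Lidskii \cite{Li} for
expansions in root vectors.

For Theorems \ref{t-conv} and \ref{t-lin} we remove both derivatives from the
nonlinearity. The first is removed by using arclength in the metric
$dy^2/P$, as is customary for rotationally symmetric Ricci flow \cite{AK}.
The second is removed by a nonlocal multiplier, a device that Kostianko and
Zelik \cite{KZ} used for inertial manifolds. We work with analytic functions,
for which the degeneracy at the free boundary is harmless. The small divisors
are then absorbed by a submultiplicative weight, without any loss in the
domain of analyticity. This is what permits the use of the inverse function
theorem.

Throughout, $B$ is the unit ball of $\R^n$, and $C,c$ are positive constants
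that may change from line to line. Vector-valued functions are holomorphic in
the usual Banach space sense.

\section{The linearized operator and its function spaces}

The operator $L=v_B^{1-\nu}\nabla\cdot(v_B^\nu\nabla\,\cdot\,)$ is symmetric
in $L^2(B,v_B^{\nu-1}dz)$, whose norm we call $\|\cdot\|_0$. It does not raise
the degree of polynomials. Hence it commutes with the orthogonal projection
$\pi_d$ onto those polynomials of degree at most $d$ which are orthogonal to
all of lower degree. Applying $L$ to $|z|^{2k}$ times a homogeneous harmonic
polynomial of degree $\ell$, we recover \eqref{eig} with $\ell+2k=d$ as the
spectrum of $-L$ on the range of $\pi_d$. In particular
$\nu d\le\lambda_{\ell k}\le C(1+d)^2$. Define $H^s$ by the norm
\[
\|w\|_s^2=\sum_d(1+d)^{2s}\|\pi_dw\|_0^2 .
\]
By the classical inequalities of Markov, Nikolskii and Bernstein, there is
$\alpha=\alpha(m,n)$ such that polynomials of degree at most $d$ satisfy
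\begin{equation}\label{poly}
\|p\|_{C^k(\bar B)}\le C_k(1+d)^{\alpha+2k}\|p\|_0,\qquad
\sup_{z\in\C^n,\,|z|\le5}|p(z)|\le C^{d+1}\|p\|_0 .
\end{equation}
Together with Jackson's approximation theorem, this shows that each $C^k$
norm is dominated by some $H^s$ norm and conversely. Set $s_0=\alpha+1$.

\begin{lemma}[Derivatives and products]\label{l-tame}
For $s>0$,
\begin{gather}
\|\nabla w\|_s+\|v_BD^2w\|_s\le C_s\|(1-L)w\|_s\le C_s'\|w\|_{s+2},
\label{ell}\\
\|fg\|_s\le C_s\big(\|f\|_s\|g\|_{s_0}+\|f\|_{s_0}\|g\|_s\big).\label{prod}
\end{gather}
\end{lemma}

\begin{proof}
Let $w$ be a polynomial, and put
$|\nabla_Sw|^2=|z|^2|\nabla w|^2-(z\cdot\nabla w)^2$. Insert
$\pa_iLw=L\pa_iw-z_i\Delta w-\nu\pa_iw$ into
$\|Lw\|_0^2=-\int v_B^\nu\nabla w\cdot\nabla Lw$ and integrate by parts. The
result is
\[
\|Lw\|_0^2+\nu\|\nabla_Sw\|_0^2=\|v_BD^2w\|_0^2
+(n+\nu-1)\int_Bv_B^\nu|\nabla w|^2dz .
\]
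Since $\lambda_{\ell k}\ge\nu\ell$, expansion in spherical harmonics gives
$\|\nabla_Sw\|_0\le C\|Lw\|_0$. So both terms on the right are at most
$C\|Lw\|_0^2$. The same then holds for $\|z\cdot\nabla w\|_0^2$, because
$\nu z\cdot\nabla w=v_B\Delta w-Lw$. As
\[
|\nabla w|^2=2v_B|\nabla w|^2+(z\cdot\nabla w)^2+|\nabla_Sw|^2,
\]
we obtain \eqref{ell} for $s=0$.

For $s>0$ and polynomials $u_j$ of degree at most $2^{j+1}$, Young's
inequality for sequences gives
\begin{equation}\label{dyad}
\Big\|\sum_ju_j\Big\|_s^2\le C_s\sum_j4^{js}\|u_j\|_0^2 .
\end{equation}
Let $\Pi_j=\sum_{2^{j-1}\le d<2^j}\pi_d$, with $\Pi_0=\pi_0$. Applying
\eqref{dyad} to $\nabla\Pi_jw$ and $v_BD^2\Pi_jw$ proves \eqref{ell}. For
\eqref{prod}, write
\[
fg=\sum_j\Pi_jf\sum_{i\le j}\Pi_ig+\sum_j\Pi_jg\sum_{i<j}\Pi_if .
\]
By \eqref{poly} the inner sums are bounded in $L^\infty$ by $C\|g\|_{s_0}$
and $C\|f\|_{s_0}$. Now apply \eqref{dyad} again.
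\end{proof}

\section{The nonlinear equation on the ball and its expansion}

We use two known results. The first is convergence to the Barenblatt solution
together with its support \cite[Ch.~18]{V}, \cite[Thm.~2]{KKV}:
\begin{equation}\label{sand}
(v_B-\delta(t))_+\le v(t,\cdot)\le(v_B+\delta(t))_+,\qquad\delta(t)\to0 .
\end{equation}
The second is the following, stated in the time unit for which
$(y_n+\tau)_+$ is the pressure of a traveling wave.

\begin{theorem}[Flatness implies smoothness {\cite[Thm.~1]{KKV}}]\label{t-kkv}
There is $\delta_0>0$ with the following property. Suppose the pressure of a
continuous weak solution on $]-1,0]\times B$ lies between
$(y_n+\tau-\delta_0)_+$ and $(y_n+\tau+\delta_0)_+$. Then in
$]-\frac12,0]\times\frac12B$ the free boundary is a uniformly smooth
hypersurface and $P$ is smooth up to it. On $\{P>0\}$ in this smaller
cylinder, all derivatives of $\nabla P$ are bounded in terms of $m$, $n$ and
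their order.
\end{theorem}

Following Koch \cite{K} and Seis \cite{S2}, we fix the free boundary by setting
\begin{equation}\label{hodo}
z=\frac{x}{\sqrt{2v+|x|^2}},\qquad 1+w(t,z)=\sqrt{2v+|x|^2}.
\end{equation}
We write $f=O_R$ if $\|f(t)\|_s=O(e^{-R't})$ for all $s$ and all $R'<R$.

\begin{lemma}[Entering the smooth regime]\label{l-enter}
For large $t$, \eqref{hodo} defines a smooth function $w=O_\nu$ on $\bar B$
which solves
\begin{equation}\label{weq}
\begin{gathered}
w_t=Lw+N(w),\qquad N(w)=(\nu-v_B)F-v_B\,z\cdot\nabla F,\\
F=\frac{|\nabla w|^2}{1+w+z\cdot\nabla w}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{sand} to the pressures
$\lambda^{1-2\beta}P(\lambda\tau,\lambda^\beta y)$ near $\tau=1$, with
$\lambda$ large. On a cylinder of size $r$ centered on its front, the
Barenblatt pressure is within $Cr^2$ of a traveling wave. After magnifying
this cylinder the flatness is $C(r+\delta/r)$. So Theorem \ref{t-kkv} applies
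for a fixed small $r$ and all large $\lambda$. Away from the front the
equation is uniformly parabolic where $P>0$. Thus $\{v(t)>0\}$ is a uniformly
smooth domain on which all derivatives of $v$ are bounded. By \eqref{sand} and
interpolation, $v-v_B\to0$ there in every $C^k$ norm. Hence $x\mapsto z$ is a
diffeomorphism of the support onto $\bar B$, and $w\to0$ in every $H^s$.

Equation \eqref{weq} is the perturbation equation of \cite[\S2]{S2}. To check
it, regard $W=\sqrt{2v+|x|^2}$ as a function of $(t,x)$. By \eqref{phi},
\[
WW_t=v\,(W\Delta W+|\nabla W|^2)+\nu W\nabla W\cdot(W\nabla W-x).
\]
With $J=1+w+z\cdot\nabla w$, the chain rule gives $W_t=Ww_t/J$,
$\nabla W=\nabla w/J$ and $W\Delta W=(\Delta w-2F-z\cdot\nabla F)/J$. Since
$v=W^2v_B(z)$ and $x=Wz$, this yields \eqref{weq}.

Let $w^\perp=w-\pi_0w$. Interpolation against the bounded high norms gives
$\|N(w)\|_0\le C\|\nabla w\|_{C^1}^2\le C\|w^\perp\|_0^{3/2}$. Therefore
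\[
\tfrac{d}{dt}\|w^\perp\|_0\le-\nu\|w^\perp\|_0+C\|w^\perp\|_0^{3/2},\qquad
\|\pi_0w_t\|_0\le C\|w^\perp\|_0^{3/2}.
\]
As $w\to0$, it follows that $\|w\|_0=O(e^{-R't})$ for each $R'<\nu$. Another
interpolation gives $w=O_\nu$.
\end{proof}

Let $\mathcal P_R$ denote the space of sums
$\sum_{\mu\in\Sigma,\,\mu<R}e^{-\mu t}q_\mu(t,z)$, where $q_\mu$ is a
polynomial whose degree in $z$ is at most $\mu/\nu$.

\begin{prop}[Expansion to all orders]\label{p-exp}
For each $R$ there is a unique $w_R\in\mathcal P_R$ with $w-w_R=O_R$.
\end{prop}

\begin{proof}
Uniqueness is clear. We start from $w_\nu=0$ and pass from $R$ to $R+\nu$.
Since $N$ is at least quadratic, $N(w)-N(w_R)=O_{R+\nu}$. The $j$-linear
Taylor term of $N$ maps polynomials of degrees $d_1,\dots,d_j$ to one of
degree at most $d_1+\dots+d_j$. Hence $N(w_R)=g+O_{R+\nu}$ with
$g\in\mathcal P_{R+\nu}$. Finite-dimensional linear algebra provides
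$\tilde w\in\mathcal P_{R+\nu}$ with $(\pa_t-L)\tilde w=g$, and then
$(\pa_t-L)(w-\tilde w)=O_{R+\nu}$.

Now use variation of constants. Integrate from $t=\infty$ on the finitely many
eigenspaces with $\lambda_{\ell k}<R+\nu$, and from a fixed time on their
complement. This shows that, up to $O_{R+\nu}$, the function $w-\tilde w$ is a
finite sum of eigenmodes $e^{-\lambda t}\psi$ with $\lambda<R+\nu$. The mode
$\lambda=0$ is absent because $w\to0$. The others lie in
$\mathcal P_{R+\nu}$, since $\deg\psi\le\lambda/\nu$.
\end{proof}

\section{Continuation to complex time and across the free boundary}

Fix $s=s_0+2$ and $\kappa=\nu/2$.

\begin{prop}[Complex time]\label{p-time}
For some $T_0$, the function $w$ extends holomorphically, with values in
$H^s$, to
\[
\Om=\{t\in\C:\ \re t>T_0,\ |\im t|<e^{\kappa(\re t-T_0)}\},
\]
and $\|w(t)\|_s\le Ce^{-\kappa\re t}$ there.
\end{prop}

\begin{proof}
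Let $E$ be the space of $u\in C([0,1];H^s)$ with $(1-L)u\in L^2(0,1;H^s)$.
Expand the denominator of $F$ in a geometric series. The part of $N$ of degree
$j\ge2$ is then a sum of at most $C^j$ products of at most $Cj$ factors, taken
from $z$, $w$, $\nabla w$ and $v_BD^2w$. By Lemma \ref{l-tame}, it comes from a
$j$-linear map with
\[
\|N_j(u_1,\dots,u_j)\|_s\le C^j\sum_i\|(1-L)u_i\|_s\prod_{l\ne i}\|u_l\|_s .
\]
So $N$ is holomorphic from a ball of $E$ to $L^2(0,1;H^s)$, and vanishes to
second order at $0$.

For $\omega\in\C$ with $\frac12<\re\omega<2$, consider
\begin{equation}\label{duh}
u(r)=e^{r\omega L}w(t_0)+\omega\int_0^re^{(r-r')\omega L}N(u(r'))\,dr',
\qquad0\le r\le1 .
\end{equation}
We have $|e^{-r\omega\lambda}|\le e^{-r\lambda/2}$. By Young's inequality on
each eigenspace, the integral operator is therefore bounded from
$L^2(0,1;H^s)$ to $E$, uniformly in $\im\omega$. The first term in
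\eqref{duh} has norm at most $C\|w(t_0)\|_{s+2}\le Ce^{-\kappa t_0}$.

Thus, for large $t_0$ and $|\im\omega|<ce^{\kappa t_0}$, the contraction
principle yields a solution $u_\omega$ which is holomorphic in $\omega$ and
has norm at most $Ce^{-\kappa t_0}$. For real $\omega$, uniqueness gives
$u_\omega(1)=w(t_0+\omega)$. So $u_\omega(1)$ continues $w$ to the rectangle
\[
\tfrac12<\re t-t_0<2,\qquad|\im t|<ce^{\kappa t_0}.
\]
These continuations agree on overlaps by the identity theorem, and the
rectangles cover $\Om$ if $T_0$ is large.
\end{proof}

Put $\Theta(\eta)=T+\eta+\sqrt{1+\eta}$ for $\re\eta\ge0$. Since
$|\Theta'-1|\le\frac12$, this map is bi-Lipschitz onto its image. Since
$\re\sqrt{1+\eta}\ge|1+\eta|^{1/2}/\sqrt2$, the image lies in $\Om$ once $T$
is large, and we fix such a $T$. For $a\ge0$ let
$\Om_a=\Theta(\{\re\eta>a\})$. Each $\Om_a$ contains a real translate of every
sector $|\arg t|\le\theta$ with $\theta<\frac\pi2$. Each point of $\Om_{a+1}$
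is the center of a disc of radius $\frac12$ inside $\Om_a$.

\begin{lemma}[Phragm\'en--Lindel\"of]\label{l-pl}
Let $f$ be holomorphic on $\Om_a$ with values in a Banach space, and let
$\|f\|\le K$. Suppose $f(t)=O(e^{-R't})$ along the real axis for every $R'<R$.
Then
\[
\|f(\Theta(\eta))\|\le Ke^{-R(\re\eta-a)}\qquad\text{for }\re\eta>a .
\]
\end{lemma}

\begin{proof}
Let $a'>a$ and $0<R'<R$. The function $e^{R'\eta}f(\Theta(a'+\eta))$ has
exponential type in $\re\eta\ge0$. It is bounded by $K$ on the imaginary axis,
and it is bounded on the positive real axis. By the Phragm\'en--Lindel\"of
theorem it is bounded in each of the two quadrants. Hence it is bounded by $K$
in the half plane. Let $a'\to a$ and $R'\to R$.
\end{proof}

\begin{prop}[Crossing the free boundary]\label{p-space}
For some $a$ there is a holomorphic function $\phi$ on
$\Om_a\times\{x\in\C^n:|x|<3\}$ with $|\phi|\le1$ and with the following
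properties. It solves \eqref{phi}. For real $t\in\Om_a$ and real $|x|<3$ we
have $v=(v_B+\phi)_+$. For each $R$ it differs from an element of
$\mathcal P_R$ by $O(e^{-R't})$, for all $R'<R$, uniformly on the complex ball
$|x|<3$.
\end{prop}

\begin{proof}
The elements of $\mathcal P_{\nu d}$ have degree less than $d$. So
Proposition \ref{p-exp} gives $\pi_dw=O_{\nu d}$. Proposition \ref{p-time} and
Lemma \ref{l-pl} improve this to
\begin{equation}\label{pid}
\|\pi_dw(\Theta(\eta))\|_0\le Ce^{-\nu d\re\eta},
\end{equation}
with $C$ independent of $d$. By \eqref{poly}, the series $\sum_d\pi_dw$
therefore converges on $\Om_a\times\{|z|\le5\}$ for large $a$. Its sum is as
small as we please; for $d=0$ we use Proposition \ref{p-time}.

The estimate $w-w_R=O(e^{-R't})$ also holds on this complex ball. For the
finitely many degrees $d\le R/\nu$ it follows from Proposition \ref{p-exp}.
For the others it follows from \eqref{pid}, since
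$\Theta^{-1}(t)=t-O(\sqrt t)$.

For $|x|<3$, the contraction principle gives a unique $z=z(t,x)$ in $|z|\le4$
with $z(1+w(t,z))=x$. Define $\phi(t,x)=(w+\frac12w^2)(t,z)$. For real
arguments,
\[
v_B(x)+\phi(t,x)=(1+w)^2v_B(z).
\]
By \eqref{hodo} this equals $v$ where $|z|\le1$. It is negative where
$|z|>1$, which is the complement of the support. Equation \eqref{phi} persists
by analytic continuation.

Finally, $w\mapsto\phi$ is a holomorphic map between spaces of bounded
holomorphic functions. Since $z$ is a scalar multiple of $x$, its Taylor terms
at $w=0$ are polynomials in the functions $(x\cdot\nabla)^kw$. These
operations do not raise the total degree. So the expansion of $w$ yields that
of $\phi$.
\end{proof}

\section{Proof of Theorem \ref{t-sum}}

\emph{Proof of {\rm(a)}.} Proposition \ref{p-space} gives $\phi$, the
expansion \eqref{exp}, and the bound on the degree in $x$. By Cauchy's
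estimates the expansion may be differentiated in $x$ on smaller balls. By
\eqref{phi} it may then be differentiated in $t$, any number of times.
Comparing terms gives
\begin{equation}\label{rec}
(\pa_t-\mu-L)p_\mu=\sum_{\mu'+\mu''=\mu}
\big(p_{\mu'}\Delta p_{\mu''}+\nu\nabla p_{\mu'}\cdot\nabla p_{\mu''}\big).
\end{equation}
On the eigenspace of $-L$ with eigenvalue $\lambda$, the operator on the left
is $\pa_t+\lambda-\mu$. If $\lambda\ne\mu$, it is invertible on polynomials in
$t$ and preserves their degree. If $\lambda=\mu$, solving \eqref{rec} raises
the degree by at most one and leaves the constant $\psi_\mu$ free. So the
$\psi_\mu$ determine the $p_\mu$. By induction, $p_\mu$ has degree at most
$\mu/\nu-1$ in $t$.

Let $m$ be irrational. Then $\mu=a\nu+b$ determines the integers $a$ and $b$.
We claim that $p_\mu$ is independent of $t$ and has degree at most $a$. If this
holds for smaller exponents, the right side of \eqref{rec} is independent of
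$t$ and has degree at most $a-2$. By \eqref{eig}, $\ker(L+\mu)$ lies in the
range of $\pi_a$. So the right side has no resonant component, and the claim
follows.

\smallskip
\emph{Proof of {\rm(b)}.} Put $m_\mu=1+\deg_tp_\mu$. Then
\begin{equation}\label{count}
M(R):=\sum_{\mu<R}m_\mu\le CR^2 .
\end{equation}
Indeed, for irrational $m$ there are at most $CR^2$ exponents below $R$ and
$m_\mu\le1$. For rational $m$ there are at most $CR$ exponents and
$m_\mu\le R/\nu$. In both cases $[j,j+1]$ contains at most $Cj$ points of
$\Sigma$. So we can choose $R_j\in[j,j+1]$ at distance at least $c/j$ from
$\Sigma$.

Choose $t_1$ so that $t_1+\{|\arg r|\le\frac{11\pi}{24}\}\subset\Om_{a+1}$,
with $a$ from Proposition \ref{p-space}. Regard $g(r)=\phi(t_1+r,\cdot)$ as a
function with values in $C(\{|x|\le2\})$, and set
\[
\hat g(\zeta)=\int_0^\infty e^{\zeta r}g(r)\,dr,\qquad\re\zeta<\nu .
\]
By \eqref{exp}, $\hat g$ extends meromorphically to $\C$. Its poles lie in
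$\Sigma$, and its principal part at $\mu$ is the transform of the $\mu$-th term
of the series.

Rotating the ray of integration within the sector gives
$\|\hat g(\zeta)\|\le C/|\zeta|$ for $|\arg\zeta|\ge\frac\pi{12}$. So the line
in the Laplace inversion formula can be bent into the contour $\mathcal C$
which runs from $\infty e^{-i\pi/12}$ through $0$ to $\infty e^{i\pi/12}$. In
the wedge $|\arg\zeta|\le\frac\pi{12}$ we have
$\re\zeta^3\ge|\zeta|^3/\sqrt2$. By dominated convergence,
\begin{equation}\label{inv}
g(r)=\lim_{\eps\downarrow0}\frac1{2\pi i}\int_{\mathcal C}
e^{-\eps\zeta^3-\zeta r}\hat g(\zeta)\,d\zeta,\qquad r>0 .
\end{equation}
We claim that on the segment $\re\zeta=R_j$ of the wedge
\begin{equation}\label{cut}
\|\hat g(\zeta)\|\le\exp(Cj^2\log j),\qquad j\ge2 .
\end{equation}
Granting this, close $\mathcal C$ along these segments. For fixed $\eps$ their
contributions tend to zero as $j\to\infty$. The pole $\mu$ is encircled
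clockwise and contributes $e^{\eps\pa_t^3}(e^{-\mu t}p_\mu)$ at $t=t_1+r$. So
\eqref{inv} becomes \eqref{abel}.

To prove \eqref{cut}, let $R=4R_j$ and $M=M(R)$, and put
\[
Q(X)=\prod_{\mu<R}(X+\mu)^{m_\mu},\qquad h=Q(\pa_r)g .
\]
The operator $Q(\pa_r)$ annihilates all terms of the series with $\mu<R$. So
$h=O(e^{-R'r})$ on the real axis for every $R'<R$. For $t_1+r\in\Om_{a+1}$,
Cauchy's estimates give $\|g^{(k)}(r)\|\le2^kk!\le(2M)^k$ for $k\le M$. Hence
$\|h\|\le(2M+R)^M$ there. Since $\Theta^{-1}(t_1+r)\ge a+1+r/2$ for $r\ge0$,
Lemma \ref{l-pl} on $\Om_{a+1}$ gives
\[
\|h(r)\|\le(2M+R)^Me^{-Rr/2},\qquad r\ge0 .
\]
Thus $\hat h$ is holomorphic for $\re\zeta<2R_j$, and
$\|\hat h\|\le(2M+R)^M$ on $\re\zeta=R_j$.

Integration by parts gives $Q(-\zeta)\hat g(\zeta)=\hat h(\zeta)+q(\zeta)$.
Here the polynomial $q$ collects the boundary terms at $r=0$, and
$\|q(\zeta)\|\le M(2M+R+|\zeta|)^M$. Finally $|Q(-\zeta)|\ge(c/j)^M$ on
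$\re\zeta=R_j$. With \eqref{count} this proves \eqref{cut}.

\smallskip
\emph{Proof of {\rm(c)}.} Under either hypothesis the two solutions have the
same polynomials $p_\mu$. By \eqref{abel} they have the same $\phi$ for large
$t$. \qed

\section{The symmetric equation in arclength coordinates}\label{s-arc}

From now on solutions are symmetric. We restrict them to a line through the
origin, so that $y\in\R$ and
\begin{equation}\label{press}
P_\tau=P\Big(P_{yy}+\frac{n-1}{y}P_y\Big)+\nu P_y^2 .
\end{equation}
When $n=1$, terms carrying the factor $n-1$ are to be omitted.

Let $T_j$ be the Chebyshev polynomials. For $\varrho>1$ and $s\ge0$, let
$\X^s_\varrho$ consist of the functions $f=\sum f_jT_j(\xi)$ with
\[
\sum_j|f_j|(1+j)^s\varrho^j<\infty .
\]
This is a Banach algebra of functions holomorphic in the ellipse
$\{\cos\theta:|\im\theta|<\log\varrho\}$. Let $\Xd^s_\varrho$ be its quotient
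by the constants, restricted to even functions if $n\ge2$. We often drop
$\varrho$. A prime denotes $\pa_\xi$, and we set
\[
\I f=-\sum_{j\ge1}f_jT_j'/j^2 .
\]
The following maps are bounded:
\begin{equation}\label{ops}
\pa_\xi:\X^{s+1}\to\X^s,\qquad
\int_0^\xi,\ \I:\X^s\to\X^{s+1},\qquad
f\mapsto\frac{f-f(0)}\xi:\X^s\to\X^s .
\end{equation}
This follows from $\varrho>1$ and the identities
\[
T_j'=2j(T_{j-1}+T_{j-3}+\cdots),\qquad
\frac{T_j-T_j(0)}{\xi}=2(T_{j-1}-T_{j-3}+\cdots),
\]
in which $T_0$ counts one half, together with
$2T_j=T_{j+1}'/(j+1)-T_{j-1}'/(j-1)$ for $j\ge2$. By Chebyshev's equation, a
holomorphic function $U$ solves $(1-\xi^2)U'-\xi U=f$ if and only if $f_0=0$
and $U=\I f$.

Let $[y_-,y_+]$ be the support at a large time $\tau$. Define a length $S$, a
parametrization $y=X(\xi)$ by $\xi\in[-1,1]$, and a new time $\sigma$ by
\[
\pi S=\int_{y_-}^{y_+}\frac{dy}{\sqrt P},\qquad
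S\arccos\xi=\int_{X(\xi)}^{y_+}\frac{dy}{\sqrt P},\qquad
d\sigma=\frac{d\tau}{S^2}.
\]
Define $f$ and $h=e^f$ by $X'=Sh$. Then $P(\tau,X)=(1-\xi^2)h^2$.

\begin{lemma}[Analyticity in arclength]\label{l-arc}
For large $\tau$, $f$ is a smooth function of $\sigma$ with values in every
$\X^s_2$. As $\tau\to\infty$, we have $\sigma\to\infty$ and $f\to0$ in
$\Xd^3_2$.
\end{lemma}

\begin{proof}
The function $\tilde X(\theta)=\tau^{-\beta}X(\cos\theta)$ solves
\[
\tilde X_{\theta\theta}=k\,(v_B+\phi)_x(\tilde X),\qquad
\tilde X(0)=\tau^{-\beta}y_+,\qquad\tilde X_\theta(0)=0,
\]
where $k=\beta S^2/(2\nu\tau)$. By Proposition \ref{p-space}, $\phi\to0$ on the
complex disc $|x|\le2$. Hence $k\to1$ and $\tau^{-\beta}y_+\to1$. In
particular $\sigma\to\infty$.

Since $\cosh1<2$, continuous dependence for complex ordinary differential
equations gives $\tilde X\to\cos\theta$ uniformly on $|\re\theta|\le4$,
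$|\im\theta|\le1$. Moreover $\tilde X$ is even about $0$ and about $\pi$. So
$\tau^{-\beta}X$ is holomorphic in $\xi$ on the ellipse with $\varrho=e>2$, and
tends to $\xi$ there. It depends smoothly on $\tau$. The lemma follows.
\end{proof}

We next derive the equation for $f$. Set $Y=\int_0^\xi h$ and
\begin{gather*}
g=\tfrac S2P_y=(1-\xi^2)h'-\xi h,\qquad K_2=\tfrac{S^2}{2}P_y/y=g/Y,\\
K_1=\tfrac{S^2}2P_{yy}=g'/h=(1-\xi^2)(f''+f'^2)-3\xi f'-1 .
\end{gather*}
Differentiating $P(\tau,X)=(1-\xi^2)h^2$ in $\sigma$ and using \eqref{press}
gives
\[
(1-\xi^2)h^2f_\sigma=(1-\xi^2)h^2\big(K_1+(n-1)K_2\big)+g\,(2\nu g+X_\sigma/S).
\]
As $g\ne0$ at $\xi=\pm1$, the last bracket vanishes there. So we may write
\begin{equation}\label{Xeq}
X_\sigma/S=-2\nu g+(1-\xi^2)hU .
\end{equation}
The previous identity then reads
\begin{equation}\label{feq}
f_\sigma=K_1+(n-1)K_2+\big((1-\xi^2)f'-\xi\big)U .
\end{equation}
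Differentiate \eqref{Xeq} in $\xi$, use $X'=Sh$, and subtract \eqref{feq}. With
$K=(2\nu+1)K_1+(n-1)K_2$ the result is $(1-\xi^2)U'-\xi U=K+S_\sigma/S$. That
is,
\begin{equation}\label{Ueq}
U=\I K,\qquad S_\sigma/S=-K_0,
\end{equation}
where $K_0$ is the zeroth Chebyshev coefficient of $K$. Thus \eqref{feq} is a
closed equation for $f$. Its right side is unchanged when a constant is added
to $f$. At $f=0$ we have $f_\sigma=-n$ and $S_\sigma/S=2\nu+n=\lambda_2$.

These steps can be reversed. Given a small solution of \eqref{feq} modulo
constants, recover $f(\sigma,0)$, $S$, $\tau$ and $X(\sigma,0)$ by integration.
For $n\ge2$ take $X(\sigma,0)=0$, which agrees with \eqref{Xeq} by parity. Then
$P=(1-\xi^2)h^2$ solves \eqref{press}. Extended by zero, $P^\nu$ is a weak
solution of \eqref{pm}, because its flux vanishes at the free boundary.

Put $\Lambda_j=2\lambda_{j+2}=(j+2)(j+n+2\nu)$ for $j\in\D$.

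\begin{prop}[Removing the derivatives from the nonlinearity]\label{p-gauge}
For each $\varrho>1$ there is a local biholomorphism $\Psi$ of
$\Xd^3_\varrho$, with $\Psi(0)=0$ and $D\Psi(0)=I$, such that $u=\Psi(f)$
transforms \eqref{feq} into
\begin{equation}\label{ueq}
u_\sigma=\A u+\N(u).
\end{equation}
Here $\N$ is holomorphic from a ball of $\Xd^3_\varrho$ into the same space,
and $\N(u)=O(\|u\|^2)$. The maps $\Psi$, $\A$, $\N$ are real and are given by
formulas independent of $\varrho$. The operator $\A$ satisfies:

{\rm(i)} $\A\xi^j=-\Lambda_j\xi^j+$ terms of lower degree;

{\rm(ii)} $\A-(1-\xi^2)\pa_\xi^2$ is bounded from $\Xd^1_\varrho$ to
$\Xd^0_\varrho$.
\end{prop}

\begin{proof}
Write $h/Y=1/\xi+r$. Since $\I[(1-\xi^2)f''-\xi f']=f'$, we have
$U=(2\nu+1)f'+U_0$, where
\begin{gather*}
U_0=\I\big[(2\nu+1)\big((1-\xi^2)f'^2-2\xi f'\big)+(n-1)K_2\big],\\
K_2=(1-\xi^2)f'/\xi-1+\big((1-\xi^2)f'-\xi\big)r .
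\end{gather*}
Set $b=U_0+(n-1)r$. By \eqref{ops}, $f\mapsto b$ is holomorphic from a ball of
$\Xd^s$ to $\X^s$ for each $s\ge1$. It vanishes at $f=0$, and $b$ is odd if $f$
is even. Equation \eqref{feq} becomes
\begin{equation}\label{feq2}
f_\sigma=\J f-n+(2\nu+2)(1-\xi^2)f'^2+\big((1-\xi^2)f'-\xi\big)b,
\end{equation}
where
\[
\J=(1-\xi^2)\pa_\xi^2+b_0\pa_\xi,\qquad
b_0=(n-1)\frac{1-\xi^2}\xi-(2\nu+4)\xi .
\]
Hence $\A=\J-\xi\,Db[0]$, which proves (ii). Modulo lower degrees, the
linearizations of $r$, $K_2$ and $b$ send $\xi^j$ to
\[
\tfrac j{j+1}\xi^{j-1},\qquad-\tfrac{j(j+2)}{j+1}\xi^j,\qquad
(4\nu+2n)\xi^{j-1}
\]
respectively, while $\J\xi^j=-j(j+n+2\nu+2)\xi^j$. This gives (i).

Define $G$ by $G'=(2\nu+2)f'+b/2$ and $G(0)=0$. Then $f\mapsto G$ is
holomorphic from a ball of $\Xd^s$ to $\X^s$ for each $s\ge1$. Define
$u=\Psi(f)$, modulo constants, by
\[
u''=e^Gf'',\qquad u'(0)=f'(0).
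\]
This map is holomorphic near $0$ in $\Xd^3$ and is tangent to the identity.

Write $\equiv$ for equality modulo holomorphic functions of $f\in\Xd^3$ with
values in $\X^1$. For $\chi=f$ and for $\chi=u$,
\[
(\J\chi)''\equiv(1-\xi^2)\chi''''+(b_0-4\xi)\chi''' .
\]
The only singular-looking term that has been dropped is
$2(n-1)(\chi'/\xi-\chi'')/\xi^2$. It lies in $\X^1$ by \eqref{ops}, because
$\chi$ is even when $n\ge2$. Differentiating \eqref{feq2} twice, and using
$b''\equiv0$, we get
\[
f_\sigma''\equiv(\J f)''+2(1-\xi^2)G'f''' .
\]
Next, $G_\sigma=DG[f]f_\sigma\equiv0$, since $f_\sigma\in\X^1$ and $G$ is
holomorphic on $\Xd^1$. Also $G''\equiv0$ and $b_0G'\equiv0$, the latter because
$G'$ is odd when $n\ge2$. Therefore
\[
u_\sigma''\equiv e^G\big[(1-\xi^2)(f''''+2G'f''')+(b_0-4\xi)f'''\big]
\equiv(\J u)'' .
\]
The number $(u_\sigma-\J u)'(0)$ is also a holomorphic function of
$f\in\Xd^3$, because derivatives at an interior point are bounded functionals.
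So $u_\sigma-\J u$ is a holomorphic function of $u=\Psi(f)$ with values in
$\Xd^3$. Since $D\Psi(0)=I$, its linear part is $\A-\J$. This is \eqref{ueq}.

The computation is an identity between functions holomorphic in the open
ellipse. Since $D\Psi(f)$ is invertible on $\Xd^3_{\varrho'}$ for a fixed
$\varrho'\in\,]1,\varrho[$ and small $f$, it carries solutions to solutions in
both directions.
\end{proof}

\begin{lemma}[The eigenbasis]\label{l-basis}
For $j\in\D$ let $e_j=T_j+\cdots$ be the polynomial with
$\A e_j=-\Lambda_je_j$ modulo constants. For every $\varrho>1$, the norm of
$\Xd^3_\varrho$ is equivalent to
\[
\Big\|\sum_j\tilde c_je_j\Big\|_\varrho:=\sum_j|\tilde c_j|(1+j)^3\varrho^j .
\]
\end{lemma}

\begin{proof}
Take $1<\varrho'<\varrho$. By (i), the matrix $(A_{ij})$ of $\A$ in the
Chebyshev basis is triangular with diagonal $-\Lambda_j$. The operator
$(1-\xi^2)\pa_\xi^2-\xi\pa_\xi$ is diagonal in this basis. So (ii) gives
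$|A_{ij}|\le Cj\varrho'^{\,j-i}$ for $i<j$. Write $e_j=\sum_{i\le j}E_{ij}T_i$,
and let $(E^{ij})$ be the inverse matrix. For $i<j$,
\[
(\Lambda_j-\Lambda_i)E_{ij}=-\sum_{i<k\le j}A_{ik}E_{kj},\qquad
(\Lambda_j-\Lambda_i)E^{ij}=\sum_{i\le k<j}E^{ik}A_{kj},
\]
and $\Lambda_j-\Lambda_i\ge(j-i)j$. So both $x_p=\varrho'^{-p}|E_{j-p,j}|$ and
$x_p=\varrho'^{-p}|E^{i,i+p}|$ satisfy $x_0=1$ and
$x_p\le\frac Cp\sum_{q<p}x_q$. Hence $x_p\le C(1+p)^C$. As $\varrho'<\varrho$,
both matrices are bounded on the weighted $\ell^1$ space.
\end{proof}

\section{Small divisors. Proof of Theorem \ref{t-lin}}

Assume \eqref{dio}.

\begin{lemma}[Absence of resonances]\label{l-res}
If $\mu=\lambda_{d_1}+\dots+\lambda_{d_k}$ with $k\ge2$ and $d_i\in\D$, then
$|\mu-\lambda_d|\ge cd^{-2\gamma}$ for every $d\in\D$.
\end{lemma}

\begin{proof}
Let $a=\sum d_i$. If $a=d$, then
$\mu-\lambda_d=\frac12(\sum d_i^2-d^2)\le-1$. Otherwise $\mu-\lambda_d$ is
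$(a-d)\nu$ plus an integer. If $|\mu-\lambda_d|\le1$, then
$a\le\mu/\nu\le Cd^2$, and \eqref{dio} applies.
\end{proof}

Let $\Sigma'$ be the additive semigroup generated by the $\Lambda_j$, and put
\[
\delta(\mu)=\min\{1,\min_j|\mu-\Lambda_j|\}.
\]
We have $\Lambda_j>6$ and $\sqrt{\Lambda_j}=j+O(1)$, and
$\Lambda_j-\Lambda_i\ge j+2$ for $i<j$. In particular at most one $\Lambda_j$
is at distance less than $1$ from $\mu$.

We shall use the two radii $2$ and $\frac32$. Let $\vartheta=\frac43$ be their
ratio, and define
\[
\Omega(\mu)=\vartheta^{\sqrt\mu}Z(\mu),\qquad
Z(\mu)=\max\Big\{1,\ \sup_{\Lambda_j\ge\mu+1}
\Lambda_j^\gamma\,\vartheta^{-\frac12\sqrt{\Lambda_j-\mu}}\Big\}.
\]
The factor $Z$ grows as $\mu$ approaches an eigenvalue from below, and drops
back on arrival. This drop pays for the small divisor.

\begin{lemma}[A weight absorbing the small divisors]\label{l-weight}
If $|\mu-\Lambda_i|<1$, then $\Omega(\mu)$ is comparable to $\vartheta^i$. For
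all $\mu,\mu'\in\Sigma'$,
\begin{equation}\label{sub}
\Omega(\mu+\mu')\le C\,\delta(\mu+\mu')\,\Omega(\mu)\,\Omega(\mu').
\end{equation}
\end{lemma}

\begin{proof}
If $|\mu-\Lambda_i|<1$, only indices $j>i$ enter $Z(\mu)$, and for these
$\Lambda_j-\mu\ge j$. So $Z(\mu)\le C$, which is the first claim.

For \eqref{sub} assume $\mu'\le\mu$. Then
$\sqrt{\mu+\mu'}\le\sqrt\mu+\frac12\sqrt{\mu'}$. Subadditivity of the square
root gives $Z(\mu+\mu')\le\vartheta^{\frac12\sqrt{\mu'}}Z(\mu)$. These two
facts prove \eqref{sub} when $\delta(\mu+\mu')=1$.

Otherwise $|\mu+\mu'-\Lambda_i|<1$ for some $i$. Then $Z(\mu+\mu')\le C$ and
$1\le\Lambda_i-\mu\le\mu'+1$. Hence
\[
\Omega(\mu)\Omega(\mu')\ge c\,\Lambda_i^\gamma\,
\vartheta^{\sqrt\mu+\frac12\sqrt{\mu'}}
\ge c\,\Lambda_i^\gamma\,\Omega(\mu+\mu').
\]
By Lemma \ref{l-res}, $\delta(\mu+\mu')\ge c\Lambda_i^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lin}]
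In this proof $\|\cdot\|_2$ and $\|\cdot\|_{3/2}$ denote the norms of Lemma
\ref{l-basis}. Write $\N=\sum_{k\ge2}\N_k$ with symmetric $k$-linear maps
$\N_k$. By Proposition \ref{p-gauge}, these are bounded by $C^k$ in both norms.
Let $\mathcal Y$ be the space of families $\mathbf u=(u_\mu)_{\mu\in\Sigma'}$
with
\[
\|\mathbf u\|_{\mathcal Y}=\sum_\mu\big(\|u_\mu\|_2
+\Omega(\mu)\|u_\mu\|_{3/2}\big)<\infty .
\]
For $\mu\in\Sigma'+\Sigma'$ define
\[
\mathcal G(\mathbf u)_\mu=-(\A+\mu)^{-1}\sum_{k\ge2}\
\sum_{\mu_1+\dots+\mu_k=\mu}\N_k(u_{\mu_1},\dots,u_{\mu_k}),
\]
and let the other components be zero. The inverse exists by Lemma \ref{l-res}.

The operator $(\A+\mu)^{-1}$ is diagonal. Its entries have modulus at most $1$,
except possibly one of modulus $1/\delta(\mu)$, at an index $i$ with
$|\mu-\Lambda_i|<1$. On $e_i$ the two norms differ by the factor
$\vartheta^i\le C\Omega(\mu)$. Hence
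\[
\|(\A+\mu)^{-1}F\|_2+\Omega(\mu)\|(\A+\mu)^{-1}F\|_{3/2}
\le\|F\|_2+C\frac{\Omega(\mu)}{\delta(\mu)}\|F\|_{3/2}.
\]
Iterating \eqref{sub} gives $\Omega(\mu)/\delta(\mu)\le C^k\prod_i\Omega(\mu_i)$
whenever $\mu=\mu_1+\dots+\mu_k$ with $k\ge2$. So the $k$-linear part of
$\mathcal G$ is bounded on $\mathcal Y$ by $C^k$. Thus $\mathcal G$ is
holomorphic near $0$ and vanishes to second order.

For $\tilde c=\sum\tilde c_je_j$, let $\mathbf c$ be the family with entries
$\tilde c_je_j$ at $\mu=\Lambda_j$ and zero elsewhere. By the first claim of
Lemma \ref{l-weight}, $\|\mathbf c\|_{\mathcal Y}\le C\|\tilde c\|_2$. For
small $\tilde c$, the equation $\mathbf u=\mathbf c+\mathcal G(\mathbf u)$
therefore has a unique small solution, and it is holomorphic in $\tilde c$. The
map
\[
\mathcal U(\tilde c)=\sum_\mu u_\mu=\tilde c+O(\|\tilde c\|_2^2)
\]
is real. By the inverse function theorem it is a local biholomorphism of
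$\Xd^3_2$.

For $\sigma\ge0$, the family $(e^{-\mu\sigma}u_\mu)$ is the fixed point
belonging to $e^{\sigma\A}\tilde c$. Hence
\begin{equation}\label{dir}
\mathcal U(e^{\sigma\A}\tilde c)=\sum_{\mu\in\Sigma'}e^{-\mu\sigma}u_\mu .
\end{equation}
By the definition of $\mathcal G$, this series solves \eqref{ueq}. Put
$\mathcal H=\Psi^{-1}\circ\mathcal U$.

By Lemma \ref{l-arc}, every symmetric solution enters the range of $\mathcal H$
and tends to $0$. Mild solutions of \eqref{ueq} are unique, because
$e^{\sigma\A}$ is a contraction semigroup and $\N$ is locally Lipschitz. So
after a shift of $\sigma$ the solution equals
$\mathcal H(e^{\sigma\A}\tilde c)$.
\end{proof}

\section{Proof of Theorem \ref{t-conv}}

Put $\zeta_1=e^{-2\nu\sigma}$ and $\zeta_2=e^{-2\sigma}$. For $\mu\in\Sigma'$,
the function $e^{-\mu\sigma}$ is a monomial in $\zeta=(\zeta_1,\zeta_2)$. We
write $\mathfrak s$ for any convergent power series in $\zeta$ whose exponents
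$\mu$ all lie in $\Sigma'$. Its coefficients may be numbers, or holomorphic
functions of $\xi$ on a fixed neighborhood of $[-1,1]$.

\smallskip
\emph{Proof of {\rm(a)}.} By \eqref{dir}, $f-f(\sigma,0)=\mathfrak s$. Hence
\[
f_\sigma=-n+\mathfrak s,\qquad S_\sigma/S=\lambda_2+\mathfrak s,\qquad
X_\sigma(\sigma,0)=S\,h(\sigma,0)\,\mathfrak s .
\]
We integrate these relations and $\tau_\sigma=S^2$ term by term. No small
divisors arise, because every $\mu\in\Sigma'$ is at least
$2\lambda_3>2\lambda_2>2\nu$. With constants of integration
$\tau_0,y_0$ and $A,A'>0$, the result is
\begin{equation}\label{back}
\begin{gathered}
\tau=\tau_0+Ae^{2\lambda_2\sigma}(1+\mathfrak s),\qquad
X=y_0+A'e^{2\nu\sigma}(\xi+\mathfrak s),\\
P=\frac{A'^2}{2\lambda_2A}\,e^{-2n\sigma}(1-\xi^2)(1+\mathfrak s).
\end{gathered}
\end{equation}
Note that $\beta=\nu/\lambda_2$, and that our normalization of the mass means
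$A'=A^\beta$. Since $e^{-2\lambda_2\sigma}=\zeta_1^2\zeta_2^n$, the function
$\tau e^{-2\lambda_2\sigma}$ is holomorphic in $\zeta$ and equals $A$ at
$\zeta=0$. Therefore
\[
\zeta\longmapsto(\tau^{-\beta},\tau^{-(m-1)\beta})=(e^{-\nu t},e^{-t})
\]
is a local biholomorphism at $0$. Likewise $x=\tau^{-\beta}X$ and $v$ are
holomorphic in $(\zeta,\xi)$. At $\zeta=0$ they reduce to $\xi$ and
$v_B(\xi)$.

Solving for $(\zeta,\xi)$ gives $\phi=\Phi(e^{-\nu t},e^{-t},x)$ on the
support, with $\Phi$ holomorphic near $\{(0,0)\}\times[-1,1]$. By uniqueness
of asymptotic expansions, the Taylor coefficients of $\Phi$ are the
polynomials $p_{a\nu+b}$. Cauchy's estimates give
$\sup_{[-1,1]}|p_{a\nu+b}|\le C^{a+b}$. These polynomials have degree at most
$a$, so by Bernstein's inequality the same bound holds on the complex ball
$|x|\le3$, with a larger $C$. The series thus converges there for large $t$.
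Its sum is $\phi$ by analytic continuation.

\smallskip
\emph{Proof of {\rm(b)}.} The last bound, at $a\nu+b=\lambda_d$, gives
\eqref{growth}. The eigenspaces of $L$ on symmetric functions are
one-dimensional, so the $c_d$ determine the $\psi_\mu$. Injectivity therefore
follows from Theorem \ref{t-sum}(c).

For surjectivity, take a small real $\tilde c=\sum\tilde c_je_j$ and any
$A>0$. From $f=\mathcal H(e^{\sigma\A}\tilde c)$ construct a solution as in
Section \ref{s-arc}, choosing the constants of integration in \eqref{back} so
that $A'=A^\beta$ and $\tau_0=y_0=0$. We compute its coefficients $c_d$ for
$d=j+2$, $j\in\D$.

Terms of degree at least two in $\tilde c$ carry exponents which are sums of
at least two eigenvalues. By Lemma \ref{l-res} they do not contribute to
$p_{\lambda_d}$. So it suffices to linearize. The variations of
$f(\sigma,0)$, $S$, $\tau$ and $X(\sigma,0)$ change $\phi$ only by polynomials
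of degree at most two. Modulo these, $v=\frac12(1-\xi^2)(1+2f)$ and
$x=\xi+\int_0^\xi f$ give
\[
\phi=(1-\xi^2)f+\xi\int_0^\xi f,\qquad
f=\tilde c_j\,e^{-\Lambda_j\sigma}e_j .
\]
The leading coefficient of $e_j$ is $2^{j-1}$. To this order,
$e^{-\Lambda_j\sigma}=A^{\lambda_d/\lambda_2}e^{-\lambda_dt}$. Hence
\[
c_d=-\frac{j\,2^{j-1}}{j+1}\,A^{\lambda_d/\lambda_2}\,\tilde c_j,
\qquad d=j+2 .
\]
Given a sequence satisfying \eqref{growth}, define $\tilde c$ by this formula.
Since $\lambda_d\ge cd^2$, the norm of $\tilde c$ in $\Xd^3_2$ is as small as
we please once $A$ is large. This realizes all $c_d$ with $d\ge3$.

Finally, replace $\rho(\tau,y)$ by $\rho(\tau-\tau_0,y-y_0)$, with $y_0=0$ if
$n\ge2$. This adds $y_0$ to $c_1$ and $-\tau_0/2$ to $c_2$. Every other new
term has an exponent which is a sum of at least two eigenvalues. By Lemma
\ref{l-res} the remaining $c_d$ are unchanged. So $c_1$ and $c_2$ can be
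prescribed as well. \qed

\end{document}
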